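# One Random Price Suffices: A Short Proof of the Logarithmic Bound for Liquid Welfare

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fotakis, Lotidis and Podimata gave a universally truthful $O(\log m)$-approximation to liquid welfare in combinatorial auctions with $m$ items and budget-constrained XOS bidders. We give a proof of under a page that works for all subadditive bidders. It posts one random price on all items and compares the sets sold at consecutive prices. It needs no supporting prices, price updates or randomized rounding. We also give a short analysis of the original mechanism, and show that the new argument combined with binary search yields the ratio $O((\log\log m)^2)$.

## 1. Setting

There is a set $U$ of $m$ items, and there are $n$ bidders. Bidder $i$ has a private budget $B_i\in[0,\infty]$ and a private monotone valuation $v_i:2^U\to\mathbb R_{\ge0}$ with $v_i(\emptyset)=0$. A valuation is *subadditive* if $v(S\cup T)\le v(S)+v(T)$ for all $S,T$. It is *XOS* if it is a maximum of nonnegative additive functions. Submodular valuations are XOS, and XOS valuations are subadditive.

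Put $b_i(S)=\min\{v_i(S),B_i\}$. The *liquid welfare* [DP] of an allocation $(S_1,\dots,S_n)$ is $\sum_i b_i(S_i)$, and $\mathrm{OPT}$ is its maximum.

Suppose bidder $i$ is offered some items at prices $\pi_j\ge0$, and write $\pi(S)=\sum_{j\in S}\pi_j$. Her *demand* is a set $S$ of offered items that maximizes $v_i(S)-\pi(S)$ subject to $\pi(S)\le B_i$, with ties broken by any fixed rule. This is the budget-constrained demand query of [FLP].

A mechanism is *universally truthful* if, for every outcome of its random choices, truthful bidders pay within their budgets and no misreport gives a bidder higher utility at a payment she can afford.

As in [FLP], the mechanism is given a scale $L>0$. We assume
$$
L\le \mathrm{OPT},\qquad\text{and at most one bidder has } b_i(U)>L. \tag{H}
$$
The assumption in [FLP], that exactly one bidder has $b_i(U)\ge L$, implies (H). Section 5 shows how to obtain $L$ truthfully. Throughout,
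$$
K=\lfloor\log_2 m\rfloor+3,\qquad p_k=2^k\,\frac{L}{4m}\quad(k\ge0),\qquad\text{so that } p_K>L .
$$

## 2. Previous work and what is new

The main theorem of Fotakis, Lotidis and Podimata [FLP, Theorem 4.1] gives a universally truthful $O(\log m)$-approximation to liquid welfare for XOS bidders. Their mechanism is that of Krysta and Vöcking [KV] with budget-constrained demands. It visits the bidders in any order, makes one query to each, and has proved ratio $32(\log_2m+3)$. They also announce an $O(\sqrt{\log m})$ bound, with details omitted. Their results on competitive markets and Bayesian bidders concern other models and are not treated here.

I know of two routes to the logarithmic bound.

1. **Overselling and rounding.** The proof in [FLP] shows that capping at a budget preserves XOS, proves an inequality for demands, and analyzes an infeasible overselling algorithm in three lemmas. It then imports two rounding lemmas from [KV].
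2. **Supporting prices and bins.** This is the shorter route. One extracts a supporting price for each item from the XOS representation of an optimum, groups items into bins by that price, and discards the cheap bins. One then proves that a suitable uniform price recovers a constant fraction of any one bin. The method goes back to [DNS, D07] and is explained in [D16, §1.2]. Lemmas 3.1 and B.2 of [FLP] supply what is needed for budgets.

Without budgets, better ratios are known through longer arguments. For XOS bidders, Dobzinski [D16] obtained $O(\sqrt{\log m})$, and the best ratio I know is $O(\log\log m)$, by Rubinstein and Singla [RS]. For subadditive bidders, Dobzinski [D07] obtained $O(\log m\log\log m)$, and the best I know is $O((\log\log m)^3)$, by Assadi, Kesselheim and Singla [AKS].

Our main contribution is the proof of the following statement.

> **Theorem 1.** Let the valuations be subadditive and assume (H). Choose $k\in\{1,\dots,K\}$ uniformly at random and price every item at $p_k$. Let the bidders, in any order, buy their demands from the remaining items. This mechanism is universally truthful, and its expected liquid welfare is at least $\mathrm{OPT}/(6K)$.

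This is the guarantee of [FLP], with the same information and queries, for a larger class of valuations and with a better constant.

The simplification is that the proof never determines a correct price for an item. It uses only the fact that an item, unless it sells at the top price, stops selling at some price. Supporting prices, the XOS capping lemma, bins, overselling and rounding all drop out. What remains is the demand inequality, which both earlier routes also need, and one set inclusion.

Two further results are independent of the proof of Theorem 1. Theorem 2 directly proves the statement of [FLP] for their own mechanism. Theorem 3 gives the ratio $O((\log\log m)^2)$ for subadditive bidders with budgets.

**Credit.** Posting one random price is a classical mechanism [DNS, D07, BBM]. Lemma 1 below is essentially [FLP, Lemma 3.3]. We reprove it with a case split that also appears in [KR]. Splitting an optimal bundle according to the run in which its items go unsold appears in [AKS], where the split is defined relative to target prices from [DKL]. To my knowledge, the new step is to dispense with target prices, by charging the cost of the items left unsold at one price to the revenue at half that price.

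## 3. The proof

**Lemma 1.** If bidder $i$ demands $S$ at prices $\pi$, and $T$ is any set of items offered to her, then
$$
\text{(a)}\quad \pi(S)\le b_i(S),\qquad\qquad \text{(b)}\quad b_i(T)\le b_i(S)+\pi(T).
$$

*Proof.* (a) The set $S$ is affordable and no worse than $\emptyset$.

(b) If $v_i(S)\ge B_i$ or $\pi(T)>B_i$, the right side is at least $B_i\ge b_i(T)$. Otherwise $T$ is affordable, so $b_i(S)=v_i(S)\ge v_i(T)-\pi(T)\ge b_i(T)-\pi(T)$. ∎

**Proof of Theorem 1.** For each $k$, a truthful bidder gets her best affordable bundle from an offer that she cannot influence. So the mechanism is universally truthful.

Fix an optimal allocation $(O_i)$ and let
$$
f(T)=\sum_i b_i(O_i\cap T).
$$
Then $f(U)=\mathrm{OPT}$. Also $f$ is subadditive, because $\min\{x+y,B\}\le\min\{x,B\}+\min\{y,B\}$ for $x,y\ge0$.

For $1\le k\le K$, let $X_k$ be the set of items sold when the price is $p_k$, and let $W_k$ be the resulting liquid welfare. Put $X_0=U$ and $W_0=L/4$. Then $p_k|X_k|\le W_k$, by Lemma 1(a) for $k\ge1$ and by definition for $k=0$.

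At price $p_k$, the items of $X_{k-1}\setminus X_k$ are never sold, so they are offered to every bidder. Apply Lemma 1(b) to $O_i\cap(X_{k-1}\setminus X_k)$ and sum over $i$. Since $p_k=2p_{k-1}$,
$$
f(X_{k-1}\setminus X_k)\;\le\; W_k+p_k|X_{k-1}|\;\le\; W_k+2W_{k-1}. \tag{1}
$$

At the top price $p_K>L$, Lemma 1(a) shows that only a bidder with $b_i(U)>L$ can buy anything. So either $X_K$ is empty, or the unique such bidder bought all of it. Her term in $f(X_K)$ is at most $W_K$, and every other term is at most $L\,|O_i\cap X_K|$. Hence
$$
f(X_K)\;\le\; W_K+p_K|X_K|\;\le\;2W_K. \tag{2}
$$

Since $X_0=U$, every item lies in $X_K$ or in some $X_{k-1}\setminus X_k$. By subadditivity, (1) and (2),
$$
\mathrm{OPT}\;\le\; f(X_K)+\sum_{k=1}^K f(X_{k-1}\setminus X_k)\;\le\;\frac L2+3\sum_{k=1}^K W_k .
$$
As $L\le \mathrm{OPT}$, the expected liquid welfare $\frac1K\sum_{k=1}^K W_k$ is at least $\mathrm{OPT}/(6K)$. ∎

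The sets $X_k$ need not be nested, and the order of the bidders may depend on the price.

## 4. The original mechanism

Theorem 4.1 of [FLP] is phrased for the following mechanism. All prices start at $p_0=L/(4m)$. Each bidder $i$ in turn names her demand $S_i$ among the unsold items. With probability $q$, independently of the past, she buys it. Whether or not she does, the prices of the items in $S_i$ double.

> **Theorem 2.** For XOS valuations satisfying (H) and any $q\in[0,1]$, this mechanism is universally truthful and has expected liquid welfare at least $\frac38\,q(1-q)^{K+1}\,\mathrm{OPT}$.

Thus every choice $q=1/\Theta(\log m)$ gives ratio $O(\log m)$. For the value $q=1/(4\log_2m+12)$ used in [FLP], we have $(1-q)^{K+1}\ge 1-q(K+1)\ge 2/3$. The bound is then at least $q\,\mathrm{OPT}/4$, twice theirs.

*Proof.* Once the coins are fixed, a bidder either gets nothing whatever she reports, or gets her demand from an offer she cannot influence. This gives truthfulness.

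Let $A=\sum_i b_i(S_i)$. Bidder $i$'s coin is independent of $S_i$, so the expected liquid welfare is $q\,\mathbb E[A]$.

Keep $(O_i)$ and $f$ from Section 3. For each $i$, take a nonnegative additive function that is at most $v_i$ and agrees with it on the set $O_i$. Scale it down so that its total on $O_i$ is $b_i(O_i)$. This defines weights $w_j$ for $j\in O_i$; unallocated items get weight $0$. A subset of $O_i$ weighs at most its value and at most $B_i$. So $w(T)\le f(T)$ for all $T$, and $w(U)=\mathrm{OPT}$.

Bidder $i$ raises the sum of all prices by the price of $S_i$, which is at most $b_i(S_i)$ by Lemma 1(a). So the final prices $\pi$ satisfy $\pi(T)\le p_0|T|+A$ for all $T$. If no item of $T$ is ever sold, then $T$ is offered to everyone at prices at most $\pi$, and Lemma 1(b) gives
$$
w(T)\le f(T)\le A+\pi(T)\le 2A+p_0|T|.
$$
Taking $T$ to be the unsold items with $w_j>p_0$, we get
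$$
2A\;\ge\sum_{j\text{ unsold}}\max\{w_j-p_0,\,0\}.
$$

After $K$ demands an item costs $p_K>L$. By (H) and Lemma 1(a), it is therefore demanded at most $K+1$ times. Each demand sells it with conditional probability $q$, so it stays unsold with probability at least $(1-q)^{K+1}$. Therefore
$$
2\,\mathbb E[A]\ge(1-q)^{K+1}\Big(\mathrm{OPT}-\frac L4\Big)\ge\frac34(1-q)^{K+1}\,\mathrm{OPT}. \qquad ∎
$$

## 5. Obtaining the scale

For the computation of $L$, [FLP] refer to standard techniques. Here is the usual sampling argument in full.

**Proposition.** If all budgets are positive, each mechanism in this paper can be run without being given $L$. It remains universally truthful and loses a factor of at most $12$.

*Proof.* Make each bidder a *witness* independently with probability $1/2$. Witnesses report $b_i(U)$, receive nothing and pay nothing. Let $L$ be the largest report, or $0$ if there is none. If $L>0$, run the mechanism on the other bidders. If $L=0$, give $U$ for free to the first non-witness with $v_i(U)>0$, if there is one. No bidder can gain by misreporting.

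For the analysis, number the bidders so that $b_1(U)\ge b_2(U)\ge\cdots$, adding a bidder of zero value if $n=1$. Condition on the event, of probability $1/4$, that bidder 2 is a witness and bidder 1 is not. Then $L=b_2(U)$.

If $L=0$, only bidder 1 can have a nonzero valuation, and the outcome is optimal. Otherwise (H) holds for the non-witnesses. Their optimum $\mathrm{OPT}'$ satisfies
$$
\mathrm{OPT}'\ge b_1(U)\ge b_2(O_2)\qquad\text{and}\qquad \mathbb E[\mathrm{OPT}']\ge\tfrac12\sum_{i\ne2}b_i(O_i).
$$
Hence $\mathbb E[\mathrm{OPT}']\ge \mathrm{OPT}/3$ under the conditioning. ∎

**Remark.** Our theorems allow zero budgets when $L$ is given. Without $L$, zero budgets rule out any ratio below $n$ for universally truthful mechanisms with nonnegative payments, so the proposition needs its hypothesis.

To see this, take one item that everyone values at $1$, and let all budgets be $0$. Some bidder $i$ wins with probability at most $1/n$. Fix random choices under which she loses, and vary only her budget. By truthfulness she pays the same amount whenever she wins. That amount is positive, since otherwise she would misreport at budget $0$. So she still loses at every sufficiently small budget $\varepsilon>0$. As $\varepsilon\to0$, her winning probability is therefore at most $1/n+o(1)$, although she alone has positive liquid value.

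## 6. A by-product: binary search

The proof of Theorem 1 needs, for each item, a price at which it is unsold in one run while it is sold at half that price in another. Binary search finds such a price in $O(\log K)$ runs, with no monotonicity required. We use a variant of the binary-search mechanism of [AKS], together with their device of moving one bidder between rounds.

Let $r=\lceil\log_2(K+2)\rceil$.

1. Independently make each bidder *idle* with probability $2/3$. Otherwise assign her to a uniformly random round in $\{1,\dots,r\}$.
2. Give each item $j$ the bounds $\ell_j=0$ and $h_j=2^r$.
3. In each round, simulate a sale of all of $U$ to that round's bidders, in a fixed order. Item $j$ costs $p_{k_j}$, where $k_j=(\ell_j+h_j)/2$. Afterwards set $\ell_j=k_j$ if $j$ was sold, and $h_j=k_j$ otherwise.
4. Implement the allocation and payments of one uniformly random round.

> **Theorem 3.** For subadditive valuations satisfying (H), this mechanism is universally truthful and has expected liquid welfare at least $\mathrm{OPT}/(12r(r+1))$.

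The ratio is $O((\log\log m)^2)$. This implies the $O(\sqrt{\log m})$ bound announced in [FLP]. With infinite budgets and Section 5, it also improves the $O((\log\log m)^3)$ bound of [AKS] for subadditive social welfare.

*Proof.* Only bidders of the implemented round receive or pay anything, and none of them can influence her own offer. This gives truthfulness.

Let $y_i$ be bidder $i$'s liquid value in her simulated round, or $0$ if she is idle, and let $W=\sum_i y_i$. The mechanism has expected liquid welfare $\mathbb E[W]/r$.

No item is sold in every round. Otherwise, in the last two rounds, two different bidders would buy it at prices at least $p_{2^r-2}\ge p_K>L$, contradicting (H) and Lemma 1(a). So every $h_j$ is updated at least once.

Let $D_t$ be the set of items whose $h_j$ is last updated in round $t$, and let $\pi_j=p_{h_j}$ for the final $h_j$. The sets $D_t$ partition $U$, and each $j\in D_t$ goes unsold in round $t$ at price $\pi_j$. At the end $\ell_j=h_j-1$, so either $\pi_j=p_1=L/(2m)$ or $j$ was sold in some round at price $\pi_j/2$. By Lemma 1(a),
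$$
\pi(U)\le 2W+L/2. \tag{3}
$$

Fix a bidder $i$ and the assignment of all other bidders. Let $D_t^{\,i}$ and $\pi^i$ denote the sets and prices obtained when $i$ is idle. Let $y_{i,t}$ be her liquid value when she is instead assigned to round $t$. That change affects nothing before her turn, so she is offered $D_t^{\,i}$ at prices $\pi^i$. Subadditivity and Lemma 1(b) give
$$
b_i(O_i)\le\sum_{t=1}^r b_i(O_i\cap D_t^{\,i})\le\sum_{t=1}^r y_{i,t}+\pi^i(O_i).
$$

Now average over the other bidders' assignments. Bidder $i$ joins each round with probability $1/(3r)$ and is idle with probability $2/3$, so
$$
\mathbb E\Big[\sum_t y_{i,t}\Big]=3r\,\mathbb E[y_i],\qquad
\mathbb E[\pi^i(O_i)]=\mathbb E[\pi(O_i)\mid i\text{ idle}]\le\tfrac32\,\mathbb E[\pi(O_i)].
$$
Summing over $i$ and using (3),
$$
\mathrm{OPT}\le 3r\,\mathbb E[W]+\tfrac32\,\mathbb E[\pi(U)]\le 3(r+1)\,\mathbb E[W]+\tfrac34L .
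$$
Since $L\le\mathrm{OPT}$, we get $\mathbb E[W]\ge \mathrm{OPT}/(12(r+1))$. ∎
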